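\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.5cm,vmargin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{mThm*}{Main Theorem}
\newtheorem*{uThm*}{Uniqueness Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}

\title{Asymptotically conical Spin(7)-manifolds\\ with full holonomy at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

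\begin{document}
\maketitle

\begin{abstract}
We construct infinitely many simply connected, asymptotically conical Spin(7)-manifolds whose asymptotic cones have holonomy equal to Spin(7). In the main family the links are 2-connected, pairwise not homotopy equivalent and, with at most two exceptions, inhomogeneous. The fourth Betti number and the dimension of the moduli space are unbounded. We also prove that the Bryant--Salamon metric is, up to scale, the only complete Spin(7)-metric with its tangent cone at infinity.
\end{abstract}

\section{Introduction}

A Spin(7)-cone is the cone over a compact nearly parallel $\mathrm{G}_2$-manifold $\Sigma$. The cone and its link are called \emph{proper} if the holonomy of the cone is all of Spin(7). There are infinitely many proper cones, since every 3-Sasakian 7-manifold carries a second, \emph{squashed}, nearly parallel $\mathrm{G}_2$-structure, which is proper \cite{GS,FKMS}. The basic questions about such a cone are whether it is the asymptotic cone of an asymptotically conical (AC) Spin(7)-manifold, and how many such manifolds there are. For Calabi--Yau cones and AC Calabi--Yau manifolds both questions have been answered by Conlon--Hein \cite{CH}, using complex geometry.

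Much less is known for proper cones. To our knowledge, three simply connected examples have been constructed. The first is the Bryant--Salamon metric on the spinor bundle $\mathbf{S}_+(S^4)$ \cite{BS}, whose link is the squashed 7-sphere. The other two are due to Lehmann \cite{Leh1} and have an Aloff--Wallach space as link. All three are of cohomogeneity one. Other AC solutions of the same ordinary differential equations live on orbifolds \cite{BS,Baz,Chi}, and the infinite families of Foscolo \cite{Fos} and Cavalleri \cite{Cav} have less than Euclidean volume growth. Our main result is an infinite family of smooth examples.

Grove--Wilking--Ziller \cite{GWZ} found a sequence of 2-connected 3-Sasakian 7-manifolds $P_k$, $k\geq 1$, with $\pi_3(P_k)=\Z_k$ and $P_1=S^7$. We give $P_k$ its squashed structure.

\begin{mThm*}
For every $k\geq 1$ there is a simply connected AC Spin(7)-manifold $M_k$ with holonomy equal to Spin(7), which is asymptotic with rate $-10/3$ to the proper cone over $P_k$. We have $b^4(M_k)=2k-1$, and for generic $\nu\in(-10/3,0)$ the moduli space of AC Spin(7)-structures of rate $\nu$ with this asymptotic cone has dimension at least $k$ at $M_k$.
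\end{mThm*}

The manifold $M_1$ is that of Bryant--Salamon. The simply connected homogeneous proper links are the squashed sphere, the Aloff--Wallach spaces, which have $b^2=1$, and the Berger space, which has $\pi_3=\Z_{10}$ \cite{FKMS}. So for $k\neq 1,10$ the link of $M_k$ is not even locally homogeneous. Theorem \ref{thm-lens} gives a second infinite family, with unbounded $b^2$, whose links are quotients of the squashed sphere. It is a Spin(7) counterpart of the AC $\mathrm{G}_2$-manifolds of Foscolo--Haskins--Nordstr\"om \cite{FHN1}, whose links are quotients of $S^3\times S^3$.

Lehmann \cite{Leh2} developed the deformation theory of AC Spin(7)-manifolds and deduced that the Bryant--Salamon metric is locally rigid up to scale. Our second result is the global statement. It makes no assumption on topology, symmetry or rate of convergence.

\begin{uThm*}
Let $M$ be a complete Spin(7)-manifold, one of whose tangent cones at infinity is the cone over the squashed 7-sphere. Then $M$ is homothetic to the Bryant--Salamon manifold. There is no AC Spin(7)-manifold whose link is the squashed $\R P^7$ or the squashed Aloff--Wallach space $N(1,1)$.
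\end{uThm*}

The three links in this statement are the regular 3-Sasakian 7-manifolds. We do not classify the AC Spin(7)-manifolds with link $P_k$ for $k\geq 2$.

The starting point for the Main Theorem is that the Bryant--Salamon construction works over any self-dual Einstein 4-orbifold of positive scalar curvature. The result is an AC Spin(7)-orbifold, whose singularities in general have no crepant resolution. We observe that for Hitchin's orbifolds \cite{Hit} with isotropy of odd order $m$ the singular set is a copy of $\R P^2$ with transverse singularity $\C^3/\Z_m$, and these singularities can always be resolved. We glue in a bundle of ALE Calabi--Yau 3-folds and correct the resulting closed 4-form. The method goes back to Joyce \cite[Chapter 13]{Joy}, who resolved flat compact orbifolds. In particular, the combination of an $L^2$-estimate with elliptic estimates at the scale of the resolution is his. For compact orbifolds with curved singular strata see Joyce--Karigiannis \cite{JK} and Majewski \cite{Maj}. We give a self-contained proof in the AC setting.

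For the Uniqueness Theorem we extend the symmetries of the cone to the manifold and then solve an ordinary differential equation. This strategy was introduced by Karigiannis--Lotay \cite{KL} for AC $\mathrm{G}_2$-manifolds; see also \cite{FHN2}. In our case the decay rate $-10/3$ is not square-integrable and the moduli space is not detected by cohomology. We deal with this by taking Lie brackets, which improves the decay of approximate symmetries.

\section{Preliminaries}

\subsection{Spin(7)-geometry}

We follow \cite{Joy} and \cite[Section 2.1]{Leh2}. A 4-form on an 8-manifold is \emph{admissible} if it is pointwise equivalent to the form $\frac12\omega^2+\operatorname{Re}\Omega$ on $\C^4$, where $(\omega,\Omega)$ is the standard $\SU(4)$-structure. An admissible form $\psi$ determines a metric and an orientation. The holonomy is contained in Spin(7) if $d\psi=0$, and then $\psi$ is called \emph{torsion-free}. The self-dual and anti-self-dual 4-forms decompose as
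\[
\Lambda^4_+=\Lambda^4_1\oplus\Lambda^4_7\oplus\Lambda^4_{27},\qquad \Lambda^4_-=\Lambda^4_{35},
\]
and the tangent space at $\psi$ to the set of admissible forms is $\Lambda^4_1\oplus\Lambda^4_7\oplus\Lambda^4_{35}$.

The inverse function theorem gives two smooth, pointwise defined maps. First, a 4-form $\phi$ which is close to an admissible form can be written uniquely as
\begin{equation}\label{defect}
\phi=\Psi+\delta(\phi),
\end{equation}
where $\Psi$ is admissible and $\delta(\phi)$ is small and of type 27 with respect to $\Psi$. Secondly, if $\Psi$ is admissible and $\eta\in\Lambda^4_{35}$ is small, there is a unique small $\Theta(\eta)\in\Lambda^4_{27}$ such that
\begin{equation}\label{Theta}
\Psi+\eta-\Theta(\eta)\quad\text{is admissible}.
\end{equation}
The map $\Theta$ vanishes to second order at $0$.

\subsection{AC Spin(7)-manifolds}

Let $\varphi_\Sigma$ be a $\mathrm{G}_2$-structure on a closed connected 7-manifold $\Sigma$ with $d\varphi_\Sigma=4*\varphi_\Sigma$. Then $\psi_C=r^3dr\wedge\varphi_\Sigma+r^4*\varphi_\Sigma$ is torsion-free on the cone $(0,\infty)\times\Sigma$. For a tensor $T$ on the end of the cone, $T=\cO(r^\lambda)$ means that $|\nabla^jT|\leq C_jr^{\lambda-j}$ for all $j\geq 0$.

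\begin{definition}
A manifold or orbifold $M$ with a complete torsion-free Spin(7)-structure $\psi$ is \emph{AC with rate} $\nu<0$ and \emph{link} $\Sigma$ if the complement of a compact set is identified with $(R,\infty)\times\Sigma$ in such a way that $\psi=\psi_C+\cO(r^\nu)$.
\end{definition}

Thus the link is always smooth. We fix a function $\rho\geq1$ on $M$ which equals $r$ far out on the end.

\begin{lemma}\label{lem-holonomy}
A simply connected AC Spin(7)-manifold with proper link has holonomy Spin(7).
\end{lemma}
\begin{proof}
Otherwise Berger's classification gives two independent parallel spinors. Their derivatives with respect to the cone metric are $\cO(r^{\nu-1})$, which is integrable along rays. So they converge to two independent parallel spinors on the cone, a contradiction.
\end{proof}

Set
\[
\cE(\Sigma,\lambda)=\{\zeta\in\Omega^3_{27}(\Sigma)\mid *d\zeta=-(\lambda+4)\zeta\}.
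\]
We use the following results of Lehmann. Section numbers refer to the arXiv version of \cite{Leh2}.

\begin{theorem}[\cite{Leh2}]\label{thm-Lehmann}
Let $(M,\psi)$ be an AC Spin(7)-manifold with proper link $\Sigma$.
\begin{enumerate}
\item[(i)] \textup{(Section 2.4)} For $\lambda\in(-4,0)$ outside a discrete set, every section of $\Lambda^4_1\oplus\Lambda^4_7$ which is $\cO(r^\lambda)$ equals $\pi_{1\oplus7}(\Lie_X\psi)$ for a vector field $X=\cO(r^{\lambda+1})$.
\item[(ii)] \textup{(Section 4)} Let $\lambda\in(-4,0)$ and let $\varepsilon>0$ be small. A closed anti-self-dual 4-form $\gamma=\cO(r^{\lambda+\varepsilon})$ satisfies
\[
\gamma=d(r^{\lambda+4}\zeta)+\Lie_{\nabla f}\psi_C+\cO(r^{\lambda-\varepsilon}),
\]
where $\zeta\in\cE(\Sigma,\lambda)$ and $f$ is a harmonic function on the cone, homogeneous of degree $\lambda+2$.
\item[(iii)] \textup{(Section 4.2)} For small $\varepsilon>0$, an exact anti-self-dual 4-form which is $\cO(r^{-4+\varepsilon})$ vanishes.
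\item[(iv)] \textup{(Section 3.1)} A Killing field which is $\cO(r^{1-\kappa})$ for some $\kappa>0$ vanishes.
\item[(v)] \textup{(Sections 2.5 and 4.2)} Suppose $b^4(\Sigma)=0$ and that $\psi$ has rate $\nu$, where $\nu\in(-4,0)$ is generic. Then the moduli space of rate $\nu$ is an orbifold whose dimension at $\psi$ is
\[
b^4_-(M)+\sum_{-4<\lambda<\nu}\dim\cE(\Sigma,\lambda).
\]
Here $b^4_-(M)$ is the negative index of the intersection form.
\end{enumerate}
\end{theorem}

\subsection{Squashed cones and Bryant--Salamon orbifolds}\label{sec-BS}

Let $S$ be a closed connected 3-Sasakian 7-manifold; see \cite{BG}. The group $\Sp(1)$ acts locally freely on $S$, and $Q=S/\Sp(1)$ is a self-dual Einstein orbifold of positive scalar curvature. There are connection forms $\eta_i$, a horizontal metric $g_H$, and horizontal 2-forms $\omega_i=g_H(J_i\cdot,\cdot)$ with $J_1J_2=-J_3$, such that
\begin{equation}\label{structure}
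d\eta_i=2\omega_i-2\eta_{jk},\qquad \omega_i\wedge\omega_i=2\vol_H .
\end{equation}
Here $\eta_{jk}=\eta_j\wedge\eta_k$, and $(i,j,k)$ always runs over the cyclic permutations of $(1,2,3)$. For $a,b>0$ the $\mathrm{G}_2$-structure
\[
\varphi_{a,b}=a^3\eta_{123}+ab^2\sum\eta_i\wedge\omega_i
\]
has metric $a^2\sum\eta_i^2+b^2g_H$, and
\[
*\varphi_{a,b}=b^4\vol_H+a^2b^2\sum\eta_{jk}\wedge\omega_i,\qquad
d\varphi_{a,b}=12ab^2\vol_H+(2a^3+2ab^2)\sum\eta_{jk}\wedge\omega_i .
\]
The squashed structure is given by $a=3/5$ and $b^2=9/5$. For these values put $e^i=a\eta_i$ and $\bar\omega_i=b^2\omega_i$. Then
\begin{equation}\label{invariant-d}
*d\,e^{123}=\tfrac23\sum e^i\wedge\bar\omega_i,\qquad
*d\sum e^i\wedge\bar\omega_i=4e^{123}+\tfrac{10}3\sum e^i\wedge\bar\omega_i ,
\end{equation}
and therefore
\begin{equation}\label{scaling-mode}
0\neq 6e^{123}-\sum e^i\wedge\bar\omega_i\in\cE(\Sigma,-10/3).
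\end{equation}

If $a$ and $b$ are functions of $\tau$, then $d\tau\wedge\varphi_{a,b}+*\varphi_{a,b}$ is closed if and only if
\begin{equation}\label{ODE}
(b^4)'=12ab^2,\qquad (a^2b^2)'=2a^3+2ab^2 .
\end{equation}
In the variable $u=b^2$ these equations read $u'=6a$ and $3\frac{d}{du}(a^2u)=a^2+u$. The general solution is
\begin{equation}\label{solution}
a^2=\tfrac15b^2\bigl(1-c\,b^{-10/3}\bigr),\qquad c\in\R .
\end{equation}
For $c=0$ this is the cone. For $c>0$ the function $a$ vanishes at a positive value of $b$, with $a'=1$ there, and the solution extends to the orbifold
\begin{equation}\label{BS-orbifold}
(S\times\mathbb{H})/\Sp(1).
\end{equation}
This is the construction of Bryant--Salamon \cite{BS}, which is local on $Q$; see also \cite{Baz,Fos}. The orbifold \eqref{BS-orbifold} is AC with rate $-10/3$, its link is $S$ with the squashed structure, and it retracts onto the zero section $Q$. Its singular points are the points $[p,0]$ for which $p$ has non-trivial stabiliser in $\Sp(1)$. For $S=S^7$ we obtain $\mathbf{S}_+(S^4)$.

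\section{Singularities along surfaces can be resolved}

Let $(M_0,\psi_0)$ be an AC Spin(7)-orbifold. We say that it is \emph{singular along a surface} if its singular set $Z$ is a closed connected surface, near which $M_0$ is locally modelled on $\R^2\times\R^6/\Gamma$ for a cyclic group $\Gamma$ acting freely on $S^5$. We allow $Z$ to be non-orientable. In Section \ref{sec-resolution} we define a smooth resolution $M\to M_0$, which is a diffeomorphism away from $Z$.

\begin{theorem}\label{thm-resolution}
Let $(M_0,\psi_0)$ be an AC Spin(7)-orbifold which is singular along a surface. For all small $t>0$ there is a complete torsion-free Spin(7)-structure $\tilde\psi_t$ on $M$ with $\tilde\psi_t=\psi_0+\cO(r^{-4})$ on the end.
\end{theorem}

\subsection{The resolution}\label{sec-resolution}

Spin(7) acts transitively on orthonormal pairs in $\R^8$, with stabiliser $\SU(3)$. So we may identify the orbifold tangent space at a point of $Z$ with $\R^2\oplus\C^3$ in such a way that $\Gamma\subset\SU(3)$ and the Spin(7)-form is $\frac12\omega^2+\operatorname{Re}\Omega$, where
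\[
\omega=dx_{12}+\omega_{\C^3},\qquad \Omega=(dx_1+i\,dx_2)\wedge\Omega_{\C^3}.
\]
Let $K$ be the normaliser of $\Gamma$ in Spin(7). It preserves the plane $\R^2$. Since $\omega$ is a multiple of the $\Lambda^2_7$-component of $dx_{12}$, an element of $K$ either fixes $(\omega,\Omega)$ or sends it to $(-\omega,\bar\Omega)$, according to whether it preserves or reverses the orientation of $\R^2$. It acts on $\C^3$ by a unitary or an anti-unitary map, respectively.

Let $\pi\colon Y\to\C^3/\Gamma$ be the $\Gamma$-Hilbert scheme. It is a projective crepant resolution \cite{BKR}, and $K/\Gamma$ acts on it by holomorphic and antiholomorphic maps. By \cite[Theorem 8.2.3]{Joy}, each ALE K\"ahler class on $Y$ contains a unique Ricci-flat ALE K\"ahler form $\omega_Y$, and outside a compact set
\begin{equation}\label{ALE}
\omega_Y=\omega_{\C^3}+d\alpha,\qquad \alpha=\cO(|z|^{-5}).
\end{equation}
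An element $k\in K$ acts on K\"ahler classes by $\pm k^*$, and this action factors through a finite group. We choose an invariant class. By uniqueness $k^*\omega_Y=\pm\omega_Y$, and by averaging we arrange that $k^*\alpha=\pm\alpha$. After rescaling $Y$, we may assume that \eqref{ALE} holds for $|z|\geq1$ and that $d\alpha$ is as small as we like there.

For $t>0$ let $Y_t$ denote $Y$ with the K\"ahler form $\omega_{Y_t}=t^2\omega_Y$, the resolution map $t\pi$ and the holomorphic volume form $\Omega_{Y_t}=(t\pi)^*\Omega_{\C^3}$. Let $Y_0=\C^3/\Gamma$.

Consider the Spin(7)-frames at points of $Z$ which identify the isotropy group with $\Gamma$. Modulo $\Gamma$, they form a principal $K/\Gamma$-bundle $P\to Z$. The surface $Z$ is totally geodesic and the isotropy action is parallel along it, so the Levi-Civita connection induces a connection on $P$. Put
\[
E_t=P\times_{K/\Gamma}Y_t,\qquad t\geq0 .
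\]
Then $E_0$ is the normal cone of $Z$. Let $s$ be the distance from the vertex in the fibres of $E_0$. We identify $\{s\leq 2s_0\}\subset E_0$ with a neighbourhood of $Z$ by the exponential map, for a small fixed $s_0>0$, and we identify $E_t$ with $E_0$ on $\{s>0\}$ by $t\pi$. Replacing this neighbourhood by its preimage in $E_t$ gives the manifold $M$. Its diffeomorphism type does not depend on $t$.

\subsection{A closed 4-form which is almost admissible}

A superscript $v$ denotes the extension of a fibrewise form by zero on the horizontal distribution. For a local orthonormal coframe $(f^1,f^2)$ of $Z$ put
\[
\hat\omega_t=f^{12}+\omega_{Y_t}^v,\qquad
\Omega_t=(f^1+if^2)\wedge\Omega_{Y_t}^v,\qquad
\hat\psi_t=\tfrac12\hat\omega_t^2+\operatorname{Re}\Omega_t .
\]
The pair $(\hat\omega_t,\Omega_t)$ is defined up to replacing it by $(-\hat\omega_t,\bar\Omega_t)$. Hence $\hat\psi_t$ is a globally defined admissible form on $E_t$. The other 2-forms and 1-forms below have the same sign ambiguity, which cancels in all 4-forms and in their primitives.

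Let $s_t=\max(s,t)$. In this subsection $T=O(h)$ means that $|\nabla^jT|\leq C_j\,h\,s_t^{-j}$ for all $j$, with respect to the metric of $\hat\psi_t$ and with constants independent of $t$.

The form $\Omega_t$ is closed. Indeed, it is fibrewise closed and parallel in the horizontal directions, and the curvature term in $d\Omega_t$ has horizontal degree three. To make $\hat\omega_t$ closed we use minimal coupling. On $\{s\geq t\}$ the form $\omega_{Y_t}$ has the invariant primitive $\lambda_0+\alpha_t$, where $\lambda_0$ is the radial primitive of $\omega_{\C^3}$ and $\alpha_t=O(t^6s^{-5})$ is the rescaling of $\alpha$. Evaluating this primitive on the generators of $K$ gives an equivariant moment map $\mu_t$, which extends over $Y_t$ because $Y$ is simply connected. Let $F$ be the curvature of $P$, with the sign for which $d(\lambda^v)=(d\lambda)^v+\lambda(F)$ for invariant fibrewise 1-forms $\lambda$. Then
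\[
\varpi_t=\hat\omega_t+\langle\mu_t,F\rangle
\]
is closed, and $\varpi_t=\varpi_0+d\alpha_t^v$ on $\{s\geq t\}$. We obtain closed 4-forms
\begin{equation}\label{closed-model}
\phi_t=\tfrac12\varpi_t^2+\operatorname{Re}\Omega_t
=\hat\psi_t+\langle\mu_t,F\rangle\wedge\omega^v_{Y_t}
=\hat\psi_t+O(s_t^2).
\end{equation}
On $\{s\geq t\}$ we have $\Omega_t=\Omega_0$ and $\mu_t-\mu_0=O(t^6s^{-4})$. Hence on this set
\begin{gather}
\hat\psi_t-\hat\psi_0=O(t^6s^{-6}),\qquad
\phi_t-\phi_0=\hat\psi_t-\hat\psi_0+O(t^6s^{-4}),\label{differences}\\
\phi_t-\phi_0=d\gamma_t,\qquad
\gamma_t=\tfrac12\alpha_t^v\wedge(\varpi_0+\varpi_t)=O(t^6s^{-5}).\label{gamma}
\end{gather}

Next we compare $\phi_0$ with the orbifold structure $\psi_0$. Because $Z$ is totally geodesic, the Jacobi equation shows that the differential of the normal exponential map agrees, on horizontal and on vertical vectors, with radial parallel transport up to $O(s^2)$. As $\psi_0$ is parallel, this gives
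\begin{equation}\label{Fermi}
\psi_0=\hat\psi_0+O(s^2).
\end{equation}
So $\psi_0-\phi_0$ is closed and $O(s^2)$. Integration along the rays in the fibres yields
\[
\psi_0-\phi_0=d\beta,\qquad\beta=O(s^3).
\]

Let $\chi$ be a cut-off function which vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. For $2t<s_0$ define
\[
\psi_t=
\begin{cases}
\phi_t+d\bigl(\chi(s/t)\beta\bigr) & \text{on }\{s\leq s_0\},\\
\psi_0+d\bigl((1-\chi(s/s_0))\gamma_t\bigr) & \text{on }\{2t\leq s\leq 2s_0\},\\
\psi_0&\text{elsewhere}.
\end{cases}
\]
On the overlap the first two expressions both equal $\psi_0+\phi_t-\phi_0$. So $\psi_t$ is a smooth closed 4-form on $M$. If $s_0$ is small, it is close to an admissible form at every point. As in \eqref{defect} we write
\[
\psi_t=\Psi_t+e_t,\qquad e_t=\delta(\psi_t).
\]

\begin{lemma}\label{lem-error}
The form $e_t$ is supported in $\{s\leq2s_0\}$. It satisfies $e_t=O(t^6s_t^{-4})$ and $\|e_t\|_{L^2}\leq Ct^5$.
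\end{lemma}
\begin{proof}
On $\{s\leq2t\}$ we have $\psi_t=\hat\psi_t+O(t^2)$ by \eqref{closed-model}. On $\{s_0\leq s\leq2s_0\}$ we have $\psi_t=\psi_0+O(t^6)$ by \eqref{gamma}. This proves the pointwise estimate in these two regions.

On $\{2t\leq s\leq s_0\}$ put $A=\psi_0-\hat\psi_0$ and $B=\hat\psi_t-\hat\psi_0$. Both are small, and \eqref{differences} gives
\[
\psi_t=\hat\psi_0+A+B+O(t^6s^{-4}).
\]
The map $\delta$ vanishes at the three admissible forms $\hat\psi_0$, $\hat\psi_0+A$ and $\hat\psi_0+B$. Therefore
\[
\delta(\hat\psi_0+A+B)=\int_0^1\!\!\int_0^1D^2\delta|_{\hat\psi_0+xA+yB}(A,B)\,dx\,dy=O(s^2\cdot t^6s^{-6}),
\]
where we used \eqref{differences} and \eqref{Fermi}. This proves the pointwise estimate. Finally,
\[
\|e_t\|^2_{L^2}\leq Ct^4\cdot t^6+C\int_t^{2s_0}t^{12}s^{-8}s^5\,ds\leq Ct^{10}.\qedhere
\]
\end{proof}

\subsection{The correction}

From now on all norms and type decompositions refer to $\Psi_t$. Its metric $g_t$ is complete. Fix a small constant $c_0>0$, and let $B_x$ be the ball of radius $c_0t\rho(x)$ around $x$. After rescaling to unit size, these balls and their doubles have bounded geometry, uniformly in $x$ and $t$, and the derivatives of $\Psi_t$ are uniformly bounded on them. This holds because near $Z$ the rescaled structure is modelled on $\R^2\times Y$, while away from $Z$ it is a small perturbation of a rescaling of $\psi_0$.

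Let $\|\cdot\|_{C^{1,1/2}(B_x)}$ be the scale-invariant H\"older norm whose zeroth order term is $\sup_{B_x}|\cdot|_{g_t}$. For a 4-form $\xi$ set
\[
\|\xi\|=\sup_{x\in M}\rho(x)^4\|\xi\|_{C^{1,1/2}(B_x)}+t^{-4}\|\xi\|_{L^2}.
\]
Lemma \ref{lem-error} gives
\begin{equation}\label{small}
\|e_t\|\leq Ct .
\end{equation}

\begin{lemma}\label{lem-inverse}
There is a linear map $R$ from self-dual 4-forms of finite norm to closed 4-forms such that the self-dual part of $R\zeta$ is $\zeta$, and $\|R\zeta\|\leq C\|\zeta\|$ with $C$ independent of $t$.
\end{lemma}
\begin{proof}
We use the orthogonal decomposition
\[
L^2(\Lambda^4)=\overline{d\,\mathcal{C}^\infty_0}\oplus\overline{d^*\mathcal{C}^\infty_0}\oplus\mathcal{H},
\]
where $\mathcal{H}$ consists of closed and coclosed forms. The Hodge star exchanges the first two summands and preserves $\mathcal{H}$. A self-dual form therefore decomposes as $\zeta=u+*u+h$, with $u$ in the first summand and $h\in\mathcal{H}$ self-dual. Put $R\zeta=2u+h$. This form is closed, its self-dual part is $\zeta$, and $\|R\zeta\|_{L^2}\leq\sqrt2\,\|\zeta\|_{L^2}$.

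From $*R\zeta=2\zeta-R\zeta$ we get $(d+d^*)R\zeta=2d^*\zeta$. The interior Schauder estimate for $d+d^*$ now gives
\[
\|R\zeta\|_{C^{1,1/2}(B_x)}\leq C\bigl(\|\zeta\|_{C^{1,1/2}(2B_x)}+(t\rho(x))^{-4}\|R\zeta\|_{L^2}\bigr)\leq C\rho(x)^{-4}\|\zeta\|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-resolution}]
Let $\zeta$ be a section of $\Lambda^4_{27}$. The form
\[
\psi_t+R\zeta=\Psi_t+\pi_{35}R\zeta+\zeta+e_t
\]
is closed. By \eqref{Theta} it is admissible if
\begin{equation}\label{fixed-point}
\zeta=-\Theta(\pi_{35}R\zeta)-e_t .
\end{equation}
Since $\Theta$ vanishes to second order and $\rho\geq1$, we have
\[
\|\Theta(\eta)-\Theta(\eta')\|\leq C(\|\eta\|+\|\eta'\|)\,\|\eta-\eta'\|
\]
for $\eta,\eta'$ of small norm. By \eqref{small} and Lemma \ref{lem-inverse}, the right-hand side of \eqref{fixed-point} is a contraction of a ball of radius $C't$ when $t$ is small. Let $\zeta$ be its fixed point and put $\xi=R\zeta$. Then
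\[
d\xi=0,\qquad d^*\xi=-2d^*\bigl(\Theta(\pi_{35}\xi)+e_t\bigr).
\]
This quasilinear first order system is overdetermined elliptic, because $D\Theta$ is small along $\xi$. Bootstrapping on the balls $B_x$ shows that $\xi$ is smooth and that $|\nabla^j\xi|\leq C_{j,t}\,\rho^{-4-j}$ for all $j$. So $\tilde\psi_t=\psi_t+\xi$ has the required properties.
\end{proof}

\section{Examples}

\subsection{Topology of the resolution}

Let $m$ be the order of $\Gamma$. It is odd, since an involution in $\SU(3)$ fixes a line. The toric variety $Y$ is simply connected and has cohomology only in degrees $0$, $2$ and $4$. Its exceptional divisors $D_j$ correspond to the elements of $\Gamma$ of age one, and give bases of $H_4(Y,\R)$ and of $H^2(Y,\R)$; see \cite{IR}. Inversion exchanges the elements of age one and two, so there are $n=(m-1)/2$ such divisors.

\begin{lemma}\label{lem-topology}
Let $M_0$ be as in Theorem \ref{thm-resolution}. Suppose that $M_0$ retracts onto a space homeomorphic to $S^4$, that its link is a rational homology sphere, and that either
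\begin{enumerate}
\item[(a)] $Z=S^2$, or
\item[(b)] $Z=\R P^2$ and $\Gamma$ acts on $\C^3$ with weights $(1,1,-2)$.
\end{enumerate}
Then $M$ is simply connected, $b^4(M)=m$ and $b^4_-(M)\geq n$. Moreover $b^2(M)=n$ in case (a) and $b^2(M)=0$ in case (b).
\end{lemma}
\begin{proof}
Write $E=E_t$. As $Y$ is simply connected, $\pi_1(E)=\pi_1(Z)=\pi_1(E_0)$. Van Kampen's theorem gives $\pi_1(M)=\pi_1(M_0)=1$.

We compute the real cohomology of $E$ from the fibration $E\to Z$. In case (a) it is $H^*(S^2)\otimes H^*(Y)$. In case (b) the divisor $D_j$ corresponds to the monomial valuation with weights $\frac1m(j,j,m-2j)$. For $m>3$ the group $K$ preserves the splitting $\C^2\oplus\C$ into weight spaces, and for $m=3$ there is only one divisor. So $K$ preserves each $D_j$. The monodromy around the generator of $\pi_1(\R P^2)$ is antiholomorphic, and hence acts by $-1$ on $H^2(Y)$ and by $+1$ on $H^4(Y)$. The cohomology of $\R P^2$ is $\R$ in degree $0$ for trivial coefficients, and $\R$ in degree $2$ for twisted coefficients.

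In both cases $E$ has no odd cohomology, $b^4(E)=2n$, and $H^4(E)\to H^4(Y)$ is onto. We also find $b^2(E)-b^2(Z)=n$ in case (a) and $b^2(E)=b^2(Z)=0$ in case (b). The Mayer--Vietoris sequence of the resolution breaks into short exact sequences
\[
0\to H^p(M_0)\to H^p(M)\oplus H^p(Z)\to H^p(E)\to0
\]
for even $p$, and the Betti numbers follow.

The map $H^4(M)\to H^4(Y)$ is onto, so the divisors $D_j$ in one fibre are independent in $H_4(M)$. They can be moved into another fibre, and so they span an isotropic subspace of dimension $n$. The intersection form is non-degenerate, because the link is a rational homology sphere. Hence $b^4_-(M)\geq n$.
\end{proof}

\subsection{Hitchin's orbifolds}

For every $m\geq1$ Hitchin \cite{Hit} constructed a self-dual Einstein orbifold $O_m$ of positive scalar curvature. Its underlying space is $S^4$. For $m>1$ its singular set is a Veronese surface $\R P^2$, with isotropy group $\Z_m$ acting by rotations of the normal plane. Let $H_m\to O_m$ be the associated 3-Sasakian $\SO(3)$-orbibundle. Grove--Wilking--Ziller \cite{GWZ} prove that $H_m$ is smooth. For $m=2k-1$ they show that its universal cover is a double cover $P_k$, which is 2-connected with $\pi_3(P_k)=\Z_k$.

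\begin{proof}[Proof of the Main Theorem]
For $k=1$ take the Bryant--Salamon manifold. The bound on the dimension follows from \eqref{scaling-mode} and Theorem \ref{thm-Lehmann} (v).

Let $k\geq2$ and $m=2k-1$. The isotropy groups of $O_m$ have odd order, so its orbifold cohomology with coefficients in $\Z_2$ is that of $S^4$. Therefore $H_m$ lifts to an $\Sp(1)$-orbibundle. The total space of this lift is a connected double cover of $H_m$, and hence equals $P_k$. It follows that $\Sp(1)$ acts freely on $P_k$ over the regular part of $O_m$, and with stabiliser $\Z_m$ over $\R P^2$.

Let $M_0=(P_k\times\mathbb{H})/\Sp(1)$ be the Bryant--Salamon orbifold \eqref{BS-orbifold}. Its singular set is the copy $Z$ of $\R P^2$ in the zero section. A generator of the isotropy group is conjugate to $e^{2\pi i/m}\in\Sp(1)$. It acts on the fibre $\mathbb{H}$ with both rotation angles equal to $2\pi/m$. A rotation of the normal plane of $Z$ in $O_m$ rotates the self-dual 2-forms and the anti-self-dual 2-forms through the same angle, up to sign. So the generator rotates this plane through $\pm4\pi/m$. Since $m$ is odd, the isotropy group acts freely on the unit normal sphere of $Z$ in $M_0$. Since it lies in $\SU(3)$, its weights are $(1,1,-2)$.

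Thus $M_0$ is singular along a surface. Theorem \ref{thm-resolution} gives AC Spin(7)-structures of rate $-10/3$ on the resolution $M_k$, whose link is $P_k$ with the squashed structure. By Lemma \ref{lem-topology} (b) the manifold $M_k$ is simply connected, with $b^4=2k-1$ and $b^4_-\geq k-1$. The holonomy is Spin(7) by Lemma \ref{lem-holonomy}. Finally, \eqref{scaling-mode} and Theorem \ref{thm-Lehmann} (v) show that the moduli space has dimension at least $(k-1)+1$.
\end{proof}

\subsection{Squashed lens spaces}

The group $\Sp(2)\times\Sp(1)$ acts on the Bryant--Salamon manifold $(S^7\times\mathbb{H})/\Sp(1)$ and preserves its Spin(7)-structure. On the link $S^7\subset\mathbb{H}^2$ the action is $(A,q)\cdot x=Axq^{-1}$.

\begin{theorem}\label{thm-lens}
Let $m\geq3$ be odd, and let $p,l$ be integers such that $p$, $p+l$ and $p-l$ are coprime to $m$. Let $\Gamma\subset\Sp(2)\times\Sp(1)$ be generated by $(e^{2\pi ip/m}\,\mathrm{Id},\,e^{2\pi il/m})$. There is a simply connected AC Spin(7)-manifold with holonomy Spin(7) whose link is the quotient of the squashed 7-sphere by $\Gamma$. It has $b^2=(m-1)/2$ and $b^4=m$.
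\end{theorem}
\begin{proof}
The weights of $\Gamma$ on $\mathbb{H}^2=\C^4$ are $p\pm l$, each occurring twice. So $\Gamma$ acts freely on $S^7$, and hence on the complement of the zero section. On the zero section $\mathbb{H}P^1$ it acts by rotations about $\C P^1$ with weight $2p$, which is coprime to $m$. Hence $\mathbf{S}_+(S^4)/\Gamma$ is singular along the surface $\C P^1$, and it retracts onto $S^4/\Gamma\cong S^4$. Now apply Theorem \ref{thm-resolution} and Lemmas \ref{lem-topology} (a) and \ref{lem-holonomy}.
\end{proof}

\section{Extension of symmetries}

We regard vector fields on the link as dilation-invariant vector fields on the cone, so that they are $\cO(r)$. An \emph{extension} of such a field $X$ is a vector field $\hat X$ on $M$ with $\hat X=X+\cO(r^{1-\kappa})$ for some $\kappa>0$. Sums and brackets of extensions are extensions of the sums and brackets.

\begin{theorem}\label{thm-symmetry}
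Let $(M,\psi)$ be an AC Spin(7)-manifold with proper link $\Sigma$, of any rate $\nu<0$. Let $\mathfrak{g}$ be a semisimple Lie algebra of vector fields on $\Sigma$ which preserve $\varphi_\Sigma$. Suppose that $\mathfrak{g}$ acts trivially on $\cE(\Sigma,\lambda)$ for all $\lambda\in(-4,0)$. Then each $X\in\mathfrak{g}$ has a unique extension with $\Lie_{\hat X}\psi=0$, and $X\mapsto\hat X$ is a homomorphism of Lie algebras.
\end{theorem}
\begin{proof}
Let $I$ be the set of all $\lambda<0$ such that every $X\in\mathfrak{g}$ has an extension with $\Lie_{\hat X}\psi=\cO(r^\lambda)$. Cutting off $X$ shows that $\nu\in I$. Put $\lambda_0=\max(\inf I,-4)$, and choose a small generic $\varepsilon>0$. Then $\lambda_0+\varepsilon\in I$.

Lie derivatives of $\psi$ have no component of type 27. By Theorem \ref{thm-Lehmann} (i), after changing $\hat X$ by a field which is $\cO(r^{\lambda_0+\varepsilon+1})$, we may therefore assume that
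\[
\gamma_X=\Lie_{\hat X}\psi=d(\hat X\lrcorner\,\psi)=\cO(r^{\lambda_0+\varepsilon})
\]
is anti-self-dual. If $\lambda_0=-4$, then $\gamma_X=0$ by Theorem \ref{thm-Lehmann} (iii), and $\hat X$ is the required extension.

Suppose that $\lambda_0>-4$, and expand $\gamma_X$ as in Theorem \ref{thm-Lehmann} (ii). The field $\nabla f$ is $\cO(r^{\lambda_0+1})$, so subtracting a cut-off of it from $\hat X$ gives another extension. For this extension
\[
\Lie_{\hat X}\psi=\xi_X+\cO(r^{\lambda_0-\varepsilon'}),\qquad
\xi_X=d(r^{\lambda_0+4}\zeta_X),\quad\zeta_X\in\cE(\Sigma,\lambda_0),
\]
with $\varepsilon'>0$. By hypothesis $\xi_X$ is $\mathfrak{g}$-invariant. Hence for $X,X'\in\mathfrak{g}$ there is $\varepsilon''>0$ such that
\[
\Lie_{[\hat X,\hat X']}\psi
=\Lie_{\hat X}\Lie_{\hat X'}\psi-\Lie_{\hat X'}\Lie_{\hat X}\psi
=\Lie_X\xi_{X'}-\Lie_{X'}\xi_X+\cO(r^{\lambda_0-\varepsilon''})
=\cO(r^{\lambda_0-\varepsilon''}).
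\]
The algebra $\mathfrak{g}$ is spanned by finitely many brackets. So $I$ contains a number smaller than $\lambda_0$, which is a contradiction.

Uniqueness follows from Theorem \ref{thm-Lehmann} (iv), and it implies that $X\mapsto\hat X$ is a homomorphism.
\end{proof}

\section{Uniqueness of the Bryant--Salamon metric}

In this section $\Sigma$ is one of $S^7$, $\R P^7$ and $N(1,1)$, with the squashed structure. It is homogeneous under $G=\Sp(2)\times\Sp(1)$ in the first two cases, and under $G=\SU(3)\times\Sp(1)$ in the third.

\subsection{Eigenforms on the link}

For $S^7$ the following proposition is stated in \cite[Section 5]{Leh2}, and we use the same method, which is due to Alexandrov--Semmelmann \cite{AS}. We include a proof because the list of representations in the arXiv version of \cite{Leh2} does not contain $V(1,0,1)$, and because we find a different eigenvalue for $V(1,1,0)$. Eigenforms on general squashed 3-Sasakian manifolds are studied by Nagy--Semmelmann \cite{NS}.

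\begin{proposition}\label{prop-spectrum}
The group $G$ acts trivially on $\cE(\Sigma,\lambda)$ for all $\lambda\in(-4,0)$.
\end{proposition}
\begin{proof}
For an irreducible representation $V$ of $G$ let $c(V)\geq0$ be its Casimir eigenvalue with respect to the Killing form. It equals $1$ on the adjoint representation of each simple factor. The metric of $\Sigma$ is a standard homogeneous metric, and by \cite[Sections 5, 7 and 8]{AS} (see also \cite[Section 5]{Leh2}) $V$ can occur in $\cE(\Sigma,\lambda)$ only if
\begin{equation}\label{Casimir}
(\lambda+4)^2-\tfrac23(\lambda+4)=\tfrac{40}3\,c(V).
\end{equation}
For $\lambda\in(-4,0)$ this forces $c(V)<1$.

On $N(1,1)$ the group acts through $\mathrm{PSU}(3)\times\SO(3)$, all of whose non-trivial irreducible representations have $c(V)\geq1$. The case of $\R P^7$ follows from that of $S^7$. So let $\Sigma=S^7$.

The representation $V(k_1,k_2,l)$ of $\Sp(2)\times\Sp(1)$, where $k_1\geq k_2\geq0$ and $l\geq0$, has
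\[
c=\tfrac1{12}(k_1^2+4k_1+k_2^2+2k_2)+\tfrac18(l^2+2l).
\]
Four non-trivial representations have $c<1$. The isotropy group is $\Sp(1)\times\Sp(1)$, and we write $U$ and $D$ for the standard representations of its two factors. Omitting tensor signs, we have \cite[Section 8]{AS}
\[
\Lambda^1=S^2D\oplus UD,\qquad
\Lambda^3_{27}=S^2US^2D\oplus US^3D\oplus UD\oplus S^4D\oplus\C ,
\]
and the four representations restrict to
\begin{gather*}
V(0,0,1)=D,\qquad V(1,0,0)=U\oplus D,\\
V(1,0,1)=UD\oplus S^2D\oplus\C,\qquad V(1,1,0)=UD\oplus\C .
\end{gather*}
By Frobenius reciprocity the first two do not occur in $\Omega^3_{27}$.

The representation $V(1,0,1)$ has multiplicity two in both $\Omega^1$ and $\Omega^3_{27}$. Consider the map $X\mapsto\pi_{27}\Lie_X\varphi_\Sigma$. Its kernel consists of the conformal vector fields. These are Killing fields, because $\Sigma$ is Einstein and not round \cite{YN}, and so they form the adjoint representation of $G$. Hence the map is bijective on the $V(1,0,1)$-isotypic components. On the other hand, each $\zeta\in\cE(\Sigma,\lambda)$ is coclosed and of type 27. It is therefore $L^2$-orthogonal to
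\[
\Lie_X\varphi_\Sigma=d(X\lrcorner\,\varphi_\Sigma)+4X\lrcorner*\varphi_\Sigma
\]
for every $X$. So $V(1,0,1)$ does not occur in $\cE(\Sigma,\lambda)$.

For $V=V(1,1,0)$ we have $c=2/3$, and \eqref{Casimir} gives $\lambda+4=10/3$. We must show that $-10/3$ is not an eigenvalue of $*d$ on the $V$-isotypic component of $\Omega^3$. Since $\Lambda^3=\C\oplus\Lambda^1\oplus\Lambda^3_{27}$, the multiplicity of $V$ in $\Omega^3$ is four. We realise $V$ as the first eigenspace of the Laplacian on the base $S^4$. For the metric $\bar g=\frac95g_H$, a function $f$ in this space satisfies $\nabla df=-\frac{20}9f\bar g$. The four copies of $V$ in $\Omega^3$ are given by
\[
\zeta_1=fe^{123},\quad
\zeta_2=f\sum e^i\wedge\bar\omega_i,\quad
\zeta_3=\sum e^{jk}\wedge\theta_i,\quad
\zeta_4=*_4df ,
\]
where $*_4$ is the Hodge star of $\bar g$ and $\theta_i=\nabla f\lrcorner\,\bar\omega_i=*_4(df\wedge\bar\omega_i)$.

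By \eqref{structure} we have $de^i=\frac23\bar\omega_i-\frac{10}3e^{jk}$. The horizontal part of $d\theta_i$ is $-\frac{40}9f\bar\omega_i$, and $J_1J_2=-J_3$ gives $*_4(\bar\omega_k\wedge\theta_j-\bar\omega_j\wedge\theta_k)=2\theta_i$. Together with \eqref{invariant-d} these identities yield
\begin{align*}
*d\zeta_1&=\tfrac23\zeta_2-\zeta_4, &
*d\zeta_2&=4\zeta_1+\tfrac{10}3\zeta_2-\zeta_3,\\
*d\zeta_3&=-\tfrac{40}9\zeta_2+\tfrac43\zeta_3, &
*d\zeta_4&=-\tfrac{80}9\zeta_1 .
\end{align*}
The characteristic polynomial of this system is
\[
q\,\bigl(q-\tfrac83\bigr)\bigl(q^2-2q-\tfrac{152}9\bigr),
\]
which does not vanish at $q=-10/3$.
\end{proof}

\subsection{Classification}

\begin{theorem}\label{thm-classification}
Let $(M,\psi)$ be an AC Spin(7)-manifold, of any rate $\nu<0$, whose link $\Sigma$ is the squashed $S^7$, $\R P^7$ or $N(1,1)$. Then $\Sigma=S^7$, and $M$ is homothetic to the Bryant--Salamon manifold.
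\end{theorem}
\begin{proof}
By Theorem \ref{thm-symmetry} and Proposition \ref{prop-spectrum}, the Lie algebra of $G$ acts on $M$ by Killing fields which preserve $\psi$. As $M$ is complete and $G$ is simply connected, this integrates to an action of $G$.

Consider the orbit through a point with $r=R\gg1$. The generators are asymptotic to vector fields which span $T\Sigma$. So this orbit is a compact connected hypersurface, which lies in $\{|r-R|\leq CR^{1-\kappa}\}$ and is transverse to $\partial_r$. It is therefore a graph over $\Sigma$. The induced action on $\Sigma$ converges in $C^1$ to the standard action as $R\to\infty$, and for large $R$ the two actions are conjugate by a diffeomorphism close to the identity \cite{Pal}. Thus $M$ has cohomogeneity one, with principal orbit $\Sigma$. Since $M$ has one end, the orbit space is a half-line $[0,\infty)$. We parametrise it by arc length $\tau$.

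The invariant 3-forms on $\Sigma$ are spanned by $\eta_{123}$ and $\sum\eta_i\wedge\omega_i$. On the end $\psi$ is close to $\psi_C$. By continuity,
\[
\psi=d\tau\wedge\varphi_{a,b}+*\varphi_{a,b}\quad\text{on }(0,\infty)\times\Sigma ,
\]
where $a,b>0$ solve \eqref{ODE}. So $a$ and $b$ are related by \eqref{solution} for some $c$.

By \eqref{ODE} both $b$ and $ab$ have positive derivative, and hence so does the volume density $a^3b^4$. If $a$ and $b$ had positive finite limits at $\tau=0$, the orbit at $\tau=0$ would be an exceptional orbit with non-zero mean curvature. This is impossible, because an element of its isotropy group reverses the normal direction. So $\tau=0$ is the end of the maximal interval of existence of the solution.

If $c<0$, then $a\to\infty$ as $\tau\to0$, whereas the Killing fields are bounded near the orbit $\tau=0$. If $c=0$, the metric is a non-flat cone and its curvature is unbounded as $\tau\to0$. Hence $c>0$, and $M$ is isometric to the metric completion \eqref{BS-orbifold}. For $\R P^7$ and $N(1,1)$ the element $-1\in\Sp(1)$ acts trivially on $\Sigma$, so this completion has singularities $\R^4\times\R^4/\{\pm1\}$ along the zero section. Therefore $\Sigma=S^7$, and different values of $c>0$ give homothetic metrics.
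\end{proof}

\begin{proof}[Proof of the Uniqueness Theorem]
The second statement is contained in Theorem \ref{thm-classification}. For the first it remains to show that $M$ is AC.

The manifold $M$ is Ricci-flat and has an 8-dimensional tangent cone at infinity, so it has Euclidean volume growth \cite{CC}. Because the link of this cone is smooth, the tangent cone is unique by Colding--Minicozzi \cite{CM}. The rescalings of $M$ then converge to it smoothly away from the vertex, and the curvature of $M$ decays quadratically. The squashed 7-sphere has no infinitesimal Einstein deformations \cite[Section 8]{AS}. So the cone is integrable in the sense of Cheeger--Tian \cite{CT}, and their theorem gives coordinates on the end in which $g=g_C+\cO(r^\nu)$ for some $\nu<0$.

The derivative of $\psi$ with respect to the cone metric is then $\cO(r^{\nu-1})$. Integrating along rays shows that $\psi$ converges with rate $\nu$ to a parallel admissible form which induces $g_C$. The cone is proper, so this form is $\psi_C$. Now Theorem \ref{thm-classification} applies.
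\end{proof}

\end{document}
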